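\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\fn}{\mathfrak n}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\SFix}{\operatorname{SFix}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Pt}{P_{\rm top}}

\title{Topological pressure via periodic points in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gelfert and Wolf recovered the topological pressure of a non-uniformly hyperbolic diffeomorphism from those saddle points whose hyperbolicity is uniform along the orbit. We show that for $C^\infty$-diffeomorphisms in any dimension the uniformity can be dropped. It suffices that the Lyapunov exponents stay away from zero, or even that $|\det(\Id-Df^n)|$ is at least $e^{-\beta n}$. The underlying local estimate answers a question of Burguet, who treated surfaces. For $C^r$-diffeomorphisms, $r>1$, we obtain a formula for the pressure to which every nondegenerate periodic point contributes with an explicit weight. We also bound the excess of the unweighted periodic sums over the pressure, and we show that the bound is optimal for every finite $r$.
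\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation}
On a hyperbolic basic set the topological pressure is the growth rate of a sum over periodic points. Without uniform hyperbolicity the two inequalities behind this formula are of a different nature. The lower bound for the periodic sums survives, by Katok's construction of horseshoes~\cite{Kat}. The upper bound fails, since the number of periodic points can grow superexponentially~\cite{Kal}. One must therefore decide which periodic points to count.

Gelfert and Wolf~\cite{GW}, extending work of Chung and Hirayama~\cite{CH}, count saddles that lie in a fixed hyperbolic set and then enlarge the set. Burguet~\cite{Bur} showed that on a surface, for a $C^\infty$-diffeomorphism, one may count at once all saddles with exponents away from zero. Liao and Tong~\cite{LT1,LT2} have recently refined this to exact asymptotics for the number of such saddles, again on surfaces. Burguet asked whether his key estimate holds in dimension three and higher. He also doubted that his bound for finite smoothness is sharp on surfaces. Our purpose is to settle both points by a single inequality, which holds in every dimension and for every smoothness $r>1$.

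\subsection{Statement of the results}
Let $M$ be a smooth Riemannian manifold of dimension $d$, let $f\colon M\to M$ be a $C^r$-diffeomorphism with $1<r\le\infty$, and let $\Lambda\subset M$ be a compact invariant set. We read $1/(r-1)$ as $0$ when $r=\infty$. We write $\Fix(f^n)$ for the set of fixed points of $f^n$ in $\Lambda$, and for such a point we put
\[
J_n(x)=\lvert\det(\Id-Df^n(x))\rvert .
\]
The point is \emph{nondegenerate} if $J_n(x)>0$. For $\alpha>0$ let $\SFix(f^n,\alpha)$ consist of the saddles in $\Fix(f^n)$ all of whose Lyapunov exponents have modulus at least $\alpha$. Let $\SFix(f^n,\alpha,c)$ be the subset on which $\|Df^k|E^s\|$ and $\|Df^{-k}|E^u\|$ are at most $c^{-1}e^{-k\alpha}$, for all $k\ge1$ and at every point of the orbit.

Let $S_n\varphi=\sum_{t=0}^{n-1}\varphi\circ f^t$, and let $\Pt$ be the topological pressure of $f|\Lambda$. The main theorem of~\cite{GW} concerns $r=2$, a locally maximal set $\Lambda$, and H\"older potentials in a certain class $C^f(\Lambda,\bR)$. It states that for $\alpha$ below a number $\delta(\varphi)>0$,
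\begin{equation}\label{GW}
\Pt(\varphi)=\lim_{c\to0}\limsup_{n\to\infty}\frac1n\log\sum_{x\in\SFix(f^n,\alpha,c)}e^{S_n\varphi(x)} .
\end{equation}

We call a continuous potential $\varphi$ \emph{$\alpha$-admissible} if $\Pt(\varphi)$ is the supremum of $h_\mu(f)+\int\varphi\,d\mu$ over the ergodic measures with positive entropy whose exponents all have modulus greater than $\alpha$. Every $\varphi\in C^f(\Lambda,\bR)$ is $\alpha$-admissible for $\alpha<\delta(\varphi)$. Our first result removes the constant $c$ from~\eqref{GW}.

\begin{theorem}\label{T1}
Let $f$ be a $C^\infty$-diffeomorphism, let $\Lambda$ be locally maximal, and let $\varphi$ be $\alpha$-admissible. Then
\begin{equation}\label{main}
\Pt(\varphi)=\limsup_{n\to\infty}\frac1n\log\sum_{x\in\SFix(f^n,\alpha)}e^{S_n\varphi(x)} .
\end{equation}
Along any subsequence realizing the limit superior, every weak$*$ accumulation point of the normalized measures $\sum_x e^{S_n\varphi(x)}\delta_x$ is an equilibrium state of $\varphi$. Both assertions remain true if $\SFix(f^n,\alpha)$ is replaced by $\{x\in\Fix(f^n)\colon J_n(x)\ge e^{-\beta n}\}$, for any $\beta\ge0$.
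\end{theorem}

In finite smoothness the points discarded in~\eqref{GW} can still be put back, provided that they are given a weight. For $x\in\Fix(f^n)$ consider the linearized orbit equation, that is, the operator
\[
(\cA_{x,n}v)_t=v_t-Df(f^{t-1}x)\,v_{t-1}\qquad\text{on}\quad\bigoplus_{t\in\bZ/n\bZ}T_{f^tx}M .
\]
Let $\sigma_1,\dots,\sigma_{dn}$ be its singular values. Their product is $J_n(x)$. For $\tau>0$ set
\[
w_{\tau,n}(x)=\prod_{i=1}^{dn}\min\{1,\sigma_i/\tau\}.
\]

\begin{theorem}\label{T2}
Let $f$ be a $C^r$-diffeomorphism, $r>1$, let $\Lambda$ be locally maximal, and let $\varphi$ be $\alpha$-admissible for some $\alpha>0$. Then for every $\theta>1/(r-1)$,
\[
\Pt(\varphi)=\lim_{\tau\to0}\limsup_{n\to\infty}\frac1n\log\sum_{x\in\Fix(f^n)}w_{\tau,n}(x)^\theta\,e^{S_n\varphi(x)} .
\]
\end{theorem}

Given $\alpha$ and $c$, we have $w_{\tau,n}=1$ on $\SFix(f^n,\alpha,c)$ for all $n$ once $\tau$ is small (see Lemma~\ref{Lhyp}). The new sum thus contains all the terms in~\eqref{GW}, together with a positive term for every other nondegenerate periodic point.

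The upper bounds require no hyperbolicity at all. Let $\cM$ be the set of invariant probability measures on $\Lambda$. Let $\Sigma^+(\mu)$ be the integrated sum of the positive exponents of $\mu\in\cM$, and put $\Sigma^+(\Lambda)=\max_{\cM}\Sigma^+$. We denote Bowen balls by $B_n(x,\varepsilon)$.

\begin{theorem}\label{T3}
Let $f$ be a $C^r$-diffeomorphism, $1<r\le\infty$, let $\Lambda$ be a compact invariant set, and let $\varphi\in C(\Lambda,\bR)$.
\begin{enumerate}
\item[(a)] For every $\theta>1/(r-1)$,
\[
\limsup_{n\to\infty}\frac1n\log\sum_{x\in\Fix(f^n)}J_n(x)^\theta e^{S_n\varphi(x)}
\le\sup_{\mu\in\cM}\Big(h_\mu(f)+\int\varphi\,d\mu+\theta\,\Sigma^+(\mu)\Big).
\]
Equality holds if $\Lambda$ is locally maximal and the supremum is approached by ergodic hyperbolic measures with positive entropy.
\item[(b)] Let $E_n=\{x\in\Fix(f^n)\colon J_n(x)\ge e^{\beta n}\}$ with $\beta\in\bR$, or let $E_n=\SFix(f^n,\beta)$ with $\beta>0$. Then
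\begin{gather}
\limsup_{n\to\infty}\frac1n\log\sum_{x\in E_n}e^{S_n\varphi(x)}
\le\sup_{\mu\in\cM}\Big(h_\mu(f)+\int\varphi\,d\mu+\frac{\Sigma^+(\mu)-\beta}{r-1}\Big),\label{glob}\\
\lim_{\varepsilon\to0}\limsup_{n\to\infty}\frac1n\log\sup_{x\in\Lambda}\#\big(E_n\cap B_n(x,\varepsilon)\big)\le\frac{\Sigma^+(\Lambda)-\beta}{r-1}.\label{loc}
\end{gather}
\end{enumerate}
\end{theorem}

For every finite $r$, Example~\ref{ex} shows that~\eqref{glob} and~\eqref{loc} are optimal already on surfaces, and that (a) fails for $\theta<1/(r-1)$.

The closest earlier work is~\cite{Bur}. For saddles of surface diffeomorphisms, Theorem~3.2 of that paper bounds the left side of~\eqref{loc} by
\[
\frac{2(3r-1)}{r(r-1)}\max\{R(f),R(f^{-1})\},
\]
where $R(f)$ is the growth rate of $\max\|Df^n\|$. Since $\Sigma^+(\Lambda)\le2R(f)$ on surfaces, \eqref{loc} improves this by a factor greater than two. For interval maps the bound~\eqref{loc} for repelling points is proved in~\cite{Bur}. For $r=\infty$, inequality~\eqref{loc} is asymptotic periodic expansiveness, and it answers the question in~\cite[Section~3]{Bur} affirmatively in all dimensions. On surfaces, formula~\eqref{main} already follows from~\cite{Bur}, and for $\varphi=0$ the results of~\cite{LT1,LT2} are finer. The passage from H\"older to continuous potentials is not new either; compare~\cite{GW2,SS}.

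Our proof uses neither invariant cones nor reparametrizations. We regard a periodic orbit as a solution of $n$ coupled equations and locate it at a sequence of finer and finer scales. At scale $\ell$ the equations are polynomial up to a relative error $\ell^{r-1}$. Roughly speaking, only the singular values of $\cA_{x,n}$ below $\ell^{r-1}$ then leave any freedom. Summing over the scales, a singular value $\sigma$ costs a factor $\sigma^{-1/(r-1)}$.

Several ingredients are borrowed. The use of Taylor polynomials and B\'ezout's theorem to count periodic points and to control small scales is due to Yomdin~\cite{Y85,Y87}. Lemma~\ref{Lcov} is an estimate of the kind studied in~\cite{YC}; we need its dependence on the dimension. To obtain it we play Lelong's inequality against a degree bound, as Gromov did in~\cite{Gro}. The operator $\cA_{x,n}$ is a periodic form of Mather's operator~\cite{Mat}. The step from local counts to entropy follows Misiurewicz's proof of the variational principle, as in~\cite[Section~2]{Bur}. A related small scale problem, the existence of symbolic extensions in all dimensions, was recently solved by Luo and Yang~\cite{LY}; their result is not used here.

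The paper is arranged as follows. Section~\ref{s2} collects background and relates $w_{\tau,n}$ to $J_n$. Section~\ref{s3} contains the estimates for polynomial maps. In Section~\ref{s4} we prove the basic local inequality, Theorem~\ref{T4}. In Section~\ref{s5} we deduce Theorems~\ref{T1}--\ref{T3} and give the example.

\section{Preliminaries}\label{s2}

\subsection{Notions from smooth ergodic theory}
The set $\Lambda$ is \emph{locally maximal} if it is the largest invariant subset of one of its neighborhoods. We write $\dist_n(x,y)=\max_{0\le t<n}\dist(f^tx,f^ty)$. We use the variational principle $\Pt(\varphi)=\sup_{\cM}(h_\mu(f)+\int\varphi\,d\mu)$, see~\cite{Wal}.

For a periodic point or an ergodic measure, $\lambda_1\le\dots\le\lambda_d$ are the Lyapunov exponents and $\chi=\min_i|\lambda_i|$. An ergodic measure is \emph{hyperbolic} if $\chi>0$. A periodic point with $\chi>0$ is a \emph{saddle} if it has exponents of both signs. Looking at the eigenvalues of $Df^n(x)$, we find for $x\in\Fix(f^n)$ that
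\begin{equation}\label{Jlow}
J_n(x)\ge(1-e^{-n\chi(x)})^d\exp\Big(n\sum_i\max\{\lambda_i(x),0\}\Big).
\end{equation}
In particular, if $\beta<\alpha$ and $n$ is large, then $J_n\ge e^{\beta n}$ on $\SFix(f^n,\alpha)$.

For a linear map $A$ between $d$-dimensional Euclidean spaces let $\|\wedge A\|=\max_{0\le j\le d}\|\wedge^jA\|$. This is the product of those singular values of $A$ that exceed $1$. The functions $\psi_m=\log\|\wedge Df^m\|$ are continuous, nonnegative and subadditive. By Oseledets' theorem and~\cite{Sch},
\begin{equation}\label{Sig}
\Sigma^+(\mu)=\lim_{m\to\infty}\frac1m\int\psi_m\,d\mu,\qquad
\Sigma^+(\Lambda)=\lim_{m\to\infty}\frac1m\max_\Lambda\psi_m .
\end{equation}

All our lower bounds come from the following known result.

\begin{proposition}\label{Pkat}
Let $\Lambda$ be locally maximal, let $\mu\in\cM$ be ergodic and hyperbolic with $h_\mu(f)>0$, and let $\varphi\in C(\Lambda,\bR)$ and $\delta>0$. Then there is a compact hyperbolic set $K\subset\Lambda$ such that
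\[
\limsup_{n\to\infty}\frac1n\log\#(\Fix(f^n)\cap K)>h_\mu(f)-\delta,
\]
and every $x\in\Fix(f^n)\cap K$ satisfies $|\frac1nS_n\varphi(x)-\int\varphi\,d\mu|<\delta$ and $|\lambda_i(x)-\lambda_i(\mu)|\le\delta$ for all $i$.
\end{proposition}

This is Katok's horseshoe theorem in the form~\cite[Theorem~3.3]{ACW}, combined with the equality of entropy and periodic growth on a horseshoe~\cite[Section~18.5]{KH}. The horseshoe is built in an arbitrarily small neighborhood of the support of $\mu$. Hence it lies in $\Lambda$, and, as in~\cite{GW}, compactness of $M$ plays no role.

\subsection{Weights and weighted pressures}
Let $T$ be a linear map between Euclidean spaces whose domain has dimension $N$. Its singular values $\sigma_1(T)\ge\dots\ge\sigma_N(T)\ge0$ are the eigenvalues of $(T^*T)^{1/2}$. Put
\[
\fn(T,\zeta)=\#\{i\colon\sigma_i(T)\le\zeta\},\qquad w_\tau(T)=\prod_i\min\{1,\sigma_i(T)/\tau\}.
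\]
By the min-max principle, $\fn(T,\zeta)$ is the largest dimension of a subspace on which $|Tv|\le\zeta|v|$. Moreover $\sigma_i(VTU)\le\|V\|\|U\|\sigma_i(T)$. Direct sums carry the Euclidean norm, and $w_{\tau,n}(x)=w_\tau(\cA_{x,n})$.

A \emph{weight} is a sequence $a=(a_n)$ of functions $a_n\colon\Fix(f^n)\to[0,\infty)$ that are constant along orbits. Both $(J_n)$ and $(w_{\tau,n})$ are weights. Define
\[
Q_n(\varphi,a)=\sum_{x\in\Fix(f^n)}a_n(x)e^{S_n\varphi(x)},\qquad
P(\varphi,a)=\limsup_{n\to\infty}\frac1n\log Q_n(\varphi,a),
\]
where $\log0=-\infty$. If $0<Q_n(\varphi,a)<\infty$, then
\[
\nu_n=Q_n(\varphi,a)^{-1}\sum_{x\in\Fix(f^n)}a_n(x)e^{S_n\varphi(x)}\delta_x
\]
belongs to $\cM$.

\begin{lemma}\label{Lhyp}
If $K\subset\Lambda$ is a compact hyperbolic set, then there is $\tau_K>0$ such that $w_{\tau,n}=1$ on $\Fix(f^n)\cap K$ for all $n$ and all $\tau\le\tau_K$.
\end{lemma}

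\begin{proof}
Let $\pi^s,\pi^u$ be the projections of the hyperbolic splitting. The equation $\cA_{x,n}v=y$ is solved by
\[
v_t=\sum_{l\ge0}Df^l\pi^sy_{t-l}-\sum_{l\ge1}Df^{-l}\pi^uy_{t+l}.
\]
The $l$-th terms define operators of norm at most $C\lambda^l$, where $C$ and $\lambda<1$ depend only on $K$. Hence $\|\cA_{x,n}^{-1}\|$ is bounded independently of $x$ and $n$.
\end{proof}

The closure of $\bigcup_n\SFix(f^n,\alpha,c)$ is hyperbolic~\cite[proof of Theorem~2]{GW}, so the lemma applies to it.

\begin{lemma}\label{Ldet}
For every $m\ge1$ there are $\tau,C>0$ such that for $n\ge2m$ and $x\in\Fix(f^n)$,
\[
J_n(x)\le C\,3^{dn/(2m)}\,w_{\tau,n}(x)\exp\Big(\frac1mS_n\psi_m(x)\Big).
\]
\end{lemma}

\begin{proof}
Both sides are constant along the orbit. Since $\psi_m\ge0$, averaging over $x,fx,\dots,f^{m-1}x$ shows that we may assume
\[
\sum_{0\le i<\lfloor n/m\rfloor}\psi_m(f^{im}x)\le\frac1mS_n\psi_m(x).
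\]
Let $\ell=\lceil n/m\rceil$. Mark the times $t_i=im$ for $0\le i<\ell$, and put $t_\ell=n$. Let $A_i=Df^{t_{i+1}-t_i}(f^{t_i}x)$. On the sum of the tangent spaces at the marked times of $\bZ/n\bZ$ define
\[
(\cB u)_{t_{i+1}}=u_{t_{i+1}}-A_iu_{t_i}.
\]
Then $|\det\cB|=J_n(x)$, so $J_n(x)=w_1(\cB)\prod_j\max\{1,\sigma_j(\cB)\}$.

The diagonal blocks of $\Id+\cB\cB^*$ are $2\,\Id+A_iA_i^*$. By Fischer's inequality~\cite[Section~7.8]{HJ}, the determinant of a positive definite matrix is at most the product of the determinants of its diagonal blocks. Therefore
\[
\prod_j\max\{1,\sigma_j(\cB)\}\le\det(\Id+\cB\cB^*)^{1/2}\le\prod_i3^{d/2}\|\wedge A_i\|
\le C\,3^{dn/(2m)}e^{S_n\psi_m(x)/m}.
\]

It remains to compare $\cB$ with $\cA=\cA_{x,n}$. Let $Uv$ agree with $v$ at the marked times and with $\cA v$ at the other times. Let $Vy$ agree with $y$ at the unmarked times, and put
\[
(Vy)_{t_{i+1}}=\sum_{t_i<t\le t_{i+1}}Df^{t_{i+1}-t}y_t .
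\]
Telescoping gives $(\cB\oplus\Id)U=V\cA$. The map $U$ is inverted by recursion from the marked times. Both $U^{-1}$ and $V$ are block diagonal, with blocks involving at most $m$ times, so their norms are bounded by some $C_1$ independent of $x$ and $n$. Hence $\sigma_j(\cB\oplus\Id)\le C_1^2\sigma_j(\cA)$. It follows that $w_1(\cB)=w_1(\cB\oplus\Id)\le w_\tau(\cA)$ for $\tau=C_1^{-2}$.
\end{proof}

\section{Polynomial maps and covering numbers}\label{s3}

We need two classical facts. By Lelong's inequality~\cite[Section~15]{Chi}, a closed complex submanifold of dimension $N$ of a complex Euclidean space has volume at least $\pi^NR^{2N}/N!$ in each ball of radius $R$ centered on it. By B\'ezout's inequality~\cite[Section~12.3]{Ful}, a system of $N$ polynomial equations of degree at most $q$ in $\bC^N$ has at most $q^N$ isolated solutions.

\begin{lemma}\label{Lsep}
Let $\Phi\colon\bC^N\to\bC^N$ be a polynomial map of degree at most $k$, and let $b\ge1$. Let $X$ be a set of points at mutual distance at least $1$ at which $|\Phi|\le b$ and $\|D\Phi^{-1}\|\le b$, where $D\Phi^{-1}$ is the inverse matrix. Then $\#X\le(160\,kN^3b^4)^N$.
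\end{lemma}

\begin{proof}
On $\{\det D\Phi\ne0\}$ define $\Psi=(\Phi,D\Phi^{-1})$, with values in $\bC^{N+N^2}$. Its graph is
\[
\mathcal V=\{(u,y,W)\colon y=\Phi(u),\ W\,D\Phi(u)=\Id\},
\]
a closed complex submanifold of dimension $N$. The open balls of radius $1/2$ around the points of $\mathcal V$ over $X$ are disjoint. Their intersections with $\mathcal V$ lie over
\[
\Omega=\{u\colon|\Phi(u)|<2b,\ \|D\Phi(u)^{-1}\|<2b\}.
\]
By Lelong's inequality, the part of $\mathcal V$ over $\Omega$ has volume at least $\#X\,(\pi/4)^N/N!$.

On $\Omega$ we have $|v|\le2b|D\Phi\,v|\le2b|D\Psi\,v|$ for every vector $v$. Thus $\Id+D\Psi^*D\Psi\le5b^2D\Psi^*D\Psi$. By the Cauchy--Binet formula, the same volume is therefore
\[
\int_\Omega\det(\Id+D\Psi^*D\Psi)\le(5b^2)^N\sum_I\int_\Omega|\det D\Psi_I|^2 .
\]
Here $\Psi_I$ runs over the choices of $N$ components of $\Psi$, of which there are at most $(2N^2)^N/N!$.

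The integrand $|\det D\Psi_I|^2$ is the real Jacobian of $\Psi_I$, and $\Psi_I(\Omega)$ lies in a polydisc of volume $(4\pi b^2)^N$. After multiplying by $\det D\Phi$ where necessary, $\Psi_I(u)=z$ becomes a system of polynomial equations of degree at most $kN$. Solutions in $\Omega$ with $\det D\Psi_I\ne0$ are isolated solutions of this system, so there are at most $(kN)^N$ of them. By the area formula each integral is at most $(4\pi b^2kN)^N$. Comparing the two bounds for the volume gives the claim.
\end{proof}

\begin{lemma}\label{Lcov}
For each $k\ge1$ there is $C_k$ with the following property. Let $F\colon\bR^N\to\bR^{N'}$ be a polynomial map of degree at most $k$, with $N'\le N$. Let $\zeta>0$, $0<\rho\le1$ and $0\le j\le N$. Then
\[
Y=\{u\in[-1,1]^N\colon|F(u)|_\infty\le\zeta\rho,\ \fn(DF(u),\zeta)\le j\}
\]
can be partitioned into at most $e^{C_kN^2}\rho^{-j}$ sets of diameter at most $2\rho$.
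\end{lemma}

\begin{proof}
Dividing $F$ by $\zeta$, we may assume $\zeta=1$. Put $l=N-j$. The case $l=0$ is a subdivision of the cube, so let $l\ge1$. For $u\in Y$ the singular values of $DF(u)$ satisfy $\sigma_l>1$. Choose an $l\times l$ minor of $DF(u)$ of largest modulus $\Delta$. There are at most $4^N$ such minors, so
\[
\sigma_1\cdots\sigma_{l-1}\le\sigma_1\cdots\sigma_l=\|\wedge^lDF(u)\|\le2^N\Delta .
\]
Let $I$ be the set of rows of the chosen minor, and let $I'$ be the set of the $j$ columns that it omits. Put $\Phi(u)=(F_I(u),u_{I'})$. Then $|\det D\Phi(u)|=\Delta$. Every nonzero cofactor of $D\Phi(u)$ is, up to sign, a minor of $DF(u)$ of size $l$ or $l-1$. Hence it has modulus at most $2^N\Delta$. Cramer's rule gives $\|D\Phi(u)^{-1}\|\le b:=N2^N$.

Divide $Y$ according to the choice of $(I,I')$. Divide further according to which of at most $(3/\rho)^j$ cubes of side at most $\rho$ contains $u_{I'}$. Consider one resulting class, and let $z$ be a corner of its cube. The map
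\[
v\mapsto\rho^{-1}\big(\Phi(\rho v)-(0,z)\big)
\]
satisfies the bounds of Lemma~\ref{Lsep} at the points $u/\rho$ with $u$ in the class. A maximal subset of the class with mutual distances at least $\rho$ therefore has at most $(160\,kN^3b^4)^N$ elements. The balls of radius $\rho$ around these elements cover the class. In total we have used at most $12^N(160\,kN^716^N)^N\rho^{-j}$ balls.
\end{proof}

\section{Periodic points in small Bowen balls}\label{s4}

We first work in Euclidean space with finite $r$. Write $r=k+s$, where $k\ge1$ is an integer and $0<s\le1$. For $g\colon\bR^d\to\bR^d$ let $[g]_r$ be the maximum of $\sup\|D^ig\|$ for $1\le i\le k$ and of the $s$-H\"older constant of $D^kg$.

Fix $H\ge1$ and consider maps $g_t$, $t\in\bZ/n\bZ$, with $[g_t]_r\le H$. The chain rule gives $B=B(d,r,H)\ge\max\{1,\log H\}$ such that $[G\circ g_t]_r\le e^B[G]_r$ for every $G$. Consequently
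\begin{equation}\label{comp}
[g_{t+m-1}\circ\dots\circ g_t]_r\le e^{Bm}\qquad(m\ge1).
\end{equation}
A \emph{cycle} is a sequence $x=(x_t)_{t\in\bZ/n\bZ}$ with $g_t(x_t)=x_{t+1}$. The distance between two cycles is $\max_t|x_t-x_t'|$. To a cycle we attach the operator
\[
(\cA_xv)_{t+1}=v_{t+1}-Dg_t(x_t)v_t .
\]
None of the constants below depends on $n$ or on the choice of the maps $g_t$.

The next lemma passes from one scale to the next. One may think of $-\log p(Z')$ as the length of a code that identifies $Z'$ within $Z$.

\begin{lemma}\label{Lstep}
Let $0<\eta<1$ be such that $\kappa:=r-1-3\eta>0$. There are $C$ and $L_*$, depending only on $d,r,H,\eta$, with the following property. Let $L\ge L_*$, and let $Z$ be a nonempty set of cycles of diameter at most $e^{-L}$. Then there are a finite partition of $Z$ into sets $Z'$ of diameter at most $e^{-(1+\eta)L}$ and numbers $p(Z')>0$ with $\sum p(Z')\le1$, such that for every $x\in Z'$,
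\begin{equation}\label{step}
-\log p(Z')\le(\eta+2\eta^2)L\;\fn(\cA_x,e^{-\kappa L})+C\big(nL^{-1/4}+L^{1/2}\big).
\end{equation}
\end{lemma}

\begin{proof}
Throughout the proof $L$ is large, and $C$ denotes constants depending only on $d,r,H,\eta$. Set
\[
m=\lfloor\eta^2L/B\rfloor,\qquad\rho=\tfrac12e^{-(\eta+\eta^2)L},\qquad\zeta=\tfrac12e^{-\kappa L}.
\]

\emph{Step 1: blocks and windows.}
Mark times $0=t_0<\dots<t_\ell=n$ with $\ell=\lceil n/m\rceil$ and gaps at most $m$. Call $[t_i,t_{i+1})$ the $i$-th \emph{block}, and let $G_i$ be the composition of the maps $g_t$ over this block. By~\eqref{comp}, $[G_i]_r\le e^{\eta^2L}$.

Put $A=\lceil L^{1/4}\rceil$. Group consecutive blocks into $q=\lceil\ell/A\rceil$ \emph{windows} of at most $A$ blocks each. Let $q'=0$ if $q=1$, and $q'=q$ otherwise. If $q\ge2$, then $q\le2\ell/A\le4n/(mA)$. So in all cases
\begin{equation}\label{q}
q'\le CnL^{-5/4},\qquad q\le q'+1 .
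\end{equation}
To a window $\omega$ we attach one variable $u_t\in\bR^d$ for each $t\in\bZ/n\bZ$ that is an endpoint of one of its blocks. Thus, when $q=1$, the two ends of the window carry the same variable. The variables form a vector $u\in\bR^N$ with $N\le d(A+1)$. For a cycle $x$ define
\[
\cB_{x,\omega}u=\big(u_{t_{i+1}}-DG_i(x_{t_i})u_{t_i}\big)_i ,
\]
where $i$ runs over the blocks of $\omega$. Let $j_\omega(x)=\fn(\cB_{x,\omega},2\zeta)$. We claim that
\begin{equation}\label{count}
\sum_\omega j_\omega(x)\le\fn(\cA_x,2\zeta)+2dq' .
\end{equation}

For each $\omega$ take a subspace of dimension $j_\omega(x)$ on which $|\cB_{x,\omega}u|\le2\zeta|u|$. If $q\ge2$, restrict to the vectors that vanish at both ends of $\omega$. This lowers the dimension by at most $2d$. Extend such a vector $u$ to $v\in(\bR^d)^{\bZ/n\bZ}$ as follows. On each block of $\omega$ start from $v_{t_i}=u_{t_i}$ and continue by $v_{t+1}=Dg_t(x_t)v_t$. Outside the blocks of $\omega$ put $v_t=0$.

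Then $|v|\ge|u|$. The vector $\cA_xv$ vanishes except at the right endpoints of the blocks of $\omega$, where it agrees with $\cB_{x,\omega}u$. So $|\cA_xv|\le2\zeta|v|$. Vectors $v$ coming from different windows have disjoint supports, and so do their images under $\cA_x$. The inequality $|\cA_xv|\le2\zeta|v|$ therefore holds on the direct sum of all these subspaces. This proves~\eqref{count}.

\emph{Step 2: one window.}
Fix $z\in Z$. For $x\in Z$ put $u_t(x)=e^L(x_t-z_t)$, so that $|u_t(x)|\le1$. Let $T_i$ be the Taylor polynomial of degree $k$ at $0$ of the map
\[
v\mapsto e^L\big(G_i(z_{t_i}+e^{-L}v)-z_{t_{i+1}}\big).
\]
On the unit ball this map and its derivative differ from $T_i$ and $DT_i$ by at most
\[
\delta:=Ce^{-(r-1-\eta^2)L}.
\]
Since $\zeta\rho/\delta=e^{2\eta(1-\eta)L}/(4C)$, we have $\delta\le\zeta\rho\le\zeta$ for large $L$.

For a window $\omega$ put $F(u)=(u_{t_{i+1}}-T_i(u_{t_i}))_i$. For $x\in Z$ we have
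\[
|F(u(x))|_\infty\le\zeta\rho,\qquad\|DF(u(x))-\cB_{x,\omega}\|\le\zeta .
\]
The second inequality gives $\fn(DF(u(x)),\zeta)\le j_\omega(x)$.

Divide $Z$ according to the value $j\in\{0,\dots,N\}$ of $j_\omega$. By Lemma~\ref{Lcov}, the $j$-th class splits into at most $e^{C_kN^2}\rho^{-j}$ pieces, on each of which $u(x)$ varies by at most $2\rho$. Assign to each of these pieces the number $(N+1)^{-1}e^{-C_kN^2}\rho^j$. The assigned numbers add up to at most $1$.

\emph{Step 3: all windows.}
Take the common refinement of the $q$ partitions from Step~2, and let $p(Z')$ be the product of the assigned numbers. Then $\sum p(Z')\le1$. Two cycles in the same set $Z'$ differ by at most $2\rho e^{-L}$ at the marked times. By~\eqref{comp} they differ at all times by at most $2\rho e^{-L}e^{\eta^2L}=e^{-(1+\eta)L}$. Since $N^2\le CL^{1/2}$, we have for $x\in Z'$
\[
-\log p(Z')\le CqL^{1/2}+\log(1/\rho)\sum_\omega j_\omega(x).
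\]
For large $L$ we have $\log(1/\rho)\le(\eta+2\eta^2)L$. Now~\eqref{step} follows from~\eqref{q} and~\eqref{count}.
\end{proof}

\begin{proposition}\label{Pcyc}
Let $\theta>1/(r-1)$ and $\tau,\gamma>0$. There is $\varepsilon=\varepsilon(d,r,H,\theta,\tau,\gamma)>0$ such that every set $Z$ of cycles of diameter at most $\varepsilon$ satisfies
\[
\sum_{x\in Z}w_\tau(\cA_x)^\theta\le e^{\gamma n}.
\]
\end{proposition}

\begin{proof}
Choose $\eta$ so small that Lemma~\ref{Lstep} applies and
\[
\theta':=\frac{(1+\eta)(1+2\eta)}{\kappa}+\eta<\theta .
\]
Let $L_0\ge L_*$ be large, and put $L_i=(1+\eta)^iL_0$ and $\varepsilon=e^{-L_0}$. Applying Lemma~\ref{Lstep} repeatedly, we obtain nested partitions of $Z$. The only cell of level $0$ is $Z$, and the cells of level $i$ have diameter at most $e^{-L_i}$. Give $Z$ the mass $1$, and give any other cell the mass of its parent multiplied by the number $p$ from the lemma. The children of a cell have total mass at most that of the cell. By induction on the deepest level, any finite family of pairwise disjoint cells has total mass at most $1$.

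Let $x\in Z$ be such that the smallest singular value $\sigma_*$ of $\cA_x$ is positive; the other cycles contribute nothing. Put $s_0=\min\{1,r-1\}$. If $x'\ne x$ is a cycle and $v=x'-x$, then
\[
|(\cA_xv)_{t+1}|=|g_t(x'_t)-g_t(x_t)-Dg_t(x_t)v_t|\le H|v_t|^{1+s_0}.
\]
Hence $\sigma_*\le H\max_t|v_t|^{s_0}$. Let $i(x)$ be the least $i\ge0$ with $He^{-s_0L_i}<\sigma_*$. Then $\{x\}$ is a cell of level $i(x)$. If $p(x)$ denotes its mass, we have $\sum_xp(x)\le1$. It is therefore enough to prove that
\begin{equation}\label{goal}
-\log p(x)\le\gamma n-\theta\log w_\tau(\cA_x).
\end{equation}

This is clear if $i(x)=0$. Otherwise we add up~\eqref{step} over $0\le i<i(x)$ and treat the three terms separately. A singular value $\sigma$ of $\cA_x$ is counted by $\fn(\cA_x,e^{-\kappa L_i})$ exactly when $\kappa L_i\le\log(1/\sigma)$. The sum of $\eta L_i$ over such $i$ is at most $(1+\eta)\kappa^{-1}\log(1/\sigma)$. So the first terms contribute at most
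\[
(\theta'-\eta)\sum_{\sigma\le e^{-\kappa L_0}}\log(1/\sigma).
\]
The second terms form a geometric series with sum at most $C'nL_0^{-1/4}$, which is at most $\gamma n$ for large $L_0$.

For the third terms put $L=L_{i(x)-1}$. By minimality of $i(x)$ we have $\sigma_*\le He^{-s_0L}\le e^{-s_0L/2}$ when $L_0$ is large. These terms thus contribute at most
\[
C'L^{1/2}\le C'L_0^{-1/2}\,\frac2{s_0}\log(1/\sigma_*)\le\eta\log(1/\sigma_*),
\]
again for large $L_0$. With $\tau_0=\exp(-\min\{\kappa,s_0/2\}L_0)$ we have shown that
\[
-\log p(x)\le\gamma n+\theta'\sum_{\sigma\le\tau_0}\log(1/\sigma).
\]
Finally, if $L_0$ is large, then $\tau_0\le\tau$ and $\theta'\log(1/\sigma)\le\theta\log(\tau/\sigma)$ for all $\sigma\le\tau_0$. This gives~\eqref{goal}. All the conditions on $L_0$ involve only $d,r,H,\theta,\tau,\gamma$.
\end{proof}

We now return to the manifold.

\begin{theorem}\label{T4}
Let $f$ be $C^r$, $1<r\le\infty$, and let $\Lambda$ be a compact invariant set. For all $\theta>1/(r-1)$ and $\tau,\gamma>0$ there is $\varepsilon>0$ such that
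\[
\sum_{x\in Z}w_{\tau,n}(x)^\theta\le e^{\gamma n}
\]
for every $n\ge1$ and every $Z\subset\Fix(f^n)$ of $\dist_n$-diameter at most $\varepsilon$.
\end{theorem}

\begin{proof}
If $r=\infty$, replace it by a finite $r$ with $\theta>1/(r-1)$. Fix $z\in Z$ and identify each $T_{f^tz}M$ isometrically with $\bR^d$. Let $g_t$ be the map $\exp_{f^{t+1}z}^{-1}\circ f\circ\exp_{f^tz}$, multiplied by a fixed cutoff function that equals $1$ near the origin and has small support. Since $\Lambda$ is compact, $[g_t]_r\le H$ with $H$ independent of $z$, $t$ and $n$.

For small $\varepsilon$, the formula $\hat x_t=\exp_{f^tz}^{-1}(f^tx)$ maps $Z$ injectively onto a set of cycles of diameter at most $2\varepsilon$. The derivatives of the exponential maps conjugate $\cA_{\hat x}$ to $\cA_{x,n}$. For small $\varepsilon$ these derivatives and their inverses have norm at most $2$. Hence $w_{\tau,n}(x)\le w_{\tau/4}(\cA_{\hat x})$, and Proposition~\ref{Pcyc} applies.
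\end{proof}

\section{Periodic points and topological pressure}\label{s5}

We first turn the local inequality into a bound for the entropy of limit measures.

\begin{proposition}\label{Pup}
Let $\varphi\in C(\Lambda,\bR)$ and $\theta>1/(r-1)$. Let $a$ be a weight that satisfies one of the following for all large $n$:
\begin{enumerate}
\item[(i)] $a_n\le w_{\tau,n}^\theta$, for some fixed $\tau>0$;
\item[(ii)] $a_n\le e^{bn}J_n^\theta$, for some fixed $b\in\bR$.
\end{enumerate}
Then $Q_n(\varphi,a)$ is finite for large $n$. Suppose that $n_i\to\infty$, $Q_{n_i}(\varphi,a)>0$ and $\nu_{n_i}\to\mu$. Then $\limsup_i\frac1{n_i}\log Q_{n_i}(\varphi,a)$ is at most
\[
h_\mu(f)+\int\varphi\,d\mu\quad\text{in case {\rm(i)}},\qquad
h_\mu(f)+\int\varphi\,d\mu+\theta\,\Sigma^+(\mu)+b\quad\text{in case {\rm(ii)}}.
\]
\end{proposition}

\begin{proof}
Write $Q_n=Q_n(\varphi,a)$. Suppose first that for large $n$
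\begin{equation}\label{dom}
a_n\le e^{b'n}\,w_{\tau,n}^\theta\,e^{S_n\psi},
\end{equation}
with $b'\in\bR$, $\tau>0$ and $\psi\in C(\Lambda,\bR)$. Given $\gamma>0$, take $\varepsilon$ from Theorem~\ref{T4}. Finitely many sets of $\dist_n$-diameter at most $\varepsilon$ cover $\Lambda$, so $Q_n<\infty$.

Let $\xi$ be a finite Borel partition of $\Lambda$ into sets of diameter at most $\varepsilon$ with $\mu$-null boundaries, and let $\xi^n=\bigvee_{t=0}^{n-1}f^{-t}\xi$. For each atom $Y$ of $\xi^n$, Theorem~\ref{T4} gives
\[
\int_Ye^{-S_n(\varphi+\psi)}\,d\nu_n\le e^{(b'+\gamma)n}/Q_n .
\]
If $\nu_n(Y)>0$, Jensen's inequality turns this into
\[
\log Q_n\le(b'+\gamma)n-\log\nu_n(Y)+\frac1{\nu_n(Y)}\int_YS_n(\varphi+\psi)\,d\nu_n .
\]
Multiply by $\nu_n(Y)/n$ and sum over $Y$. As $\nu_n$ is invariant, $\frac1lH_{\nu_n}(\xi^l)$ is nonincreasing in $l$. Therefore, for $l\le n$,
\[
\frac1n\log Q_n\le b'+\gamma+\frac1lH_{\nu_n}(\xi^l)+\int(\varphi+\psi)\,d\nu_n .
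\]
Let $n=n_i\to\infty$, then $l\to\infty$, and then $\gamma\to0$. We obtain
\begin{equation}\label{mis}
\limsup_{i\to\infty}\frac1{n_i}\log Q_{n_i}\le h_\mu(f)+\int(\varphi+\psi)\,d\mu+b' .
\end{equation}

Case (i) is~\eqref{dom} with $b'=0$ and $\psi=0$. In case (ii), Lemma~\ref{Ldet} shows that for every $m$ condition~\eqref{dom} holds with $\psi=\theta\psi_m/m$, $b'=b+\theta d(\log3)/m$ and some $\tau=\tau(m)$. The measure $\mu$ does not depend on $m$. We may thus let $m\to\infty$ in~\eqref{mis} and use~\eqref{Sig}.
\end{proof}

If $P(\varphi,a)>-\infty$ in Proposition~\ref{Pup}, then every subsequence realizing $P(\varphi,a)$ has a further subsequence along which $\nu_n$ converges. So the proposition bounds $P(\varphi,a)$ itself. The opposite bounds are as in~\cite{GW}.

\begin{proposition}\label{Plow}
Let $\Lambda$ be locally maximal, let $\varphi\in C(\Lambda,\bR)$ and $\theta>0$, and let $\mu\in\cM$ be ergodic with $h_\mu(f)>0$ and $\chi(\mu)>\alpha>0$. Put $\mathcal F=h_\mu(f)+\int\varphi\,d\mu$. Then
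\[
P(\varphi,1_{\SFix(f^n,\alpha)})\ge\mathcal F,\qquad
\lim_{\tau\to0}P(\varphi,w_{\tau,n}^\theta)\ge\mathcal F,\qquad
P(\varphi,J_n^\theta)\ge\mathcal F+\theta\,\Sigma^+(\mu).
\]
\end{proposition}

\begin{proof}
The limit in $\tau$ exists because $w_{\tau,n}$ is monotone in $\tau$. By Ruelle's inequality for $f$ and $f^{-1}$, the measure $\mu$ has exponents of both signs. Take $0<\delta<\chi(\mu)-\alpha$ and $K$ as in Proposition~\ref{Pkat}. Then $\Fix(f^n)\cap K\subset\SFix(f^n,\alpha)$, and the sum of $e^{S_n\varphi}$ over $\Fix(f^n)\cap K$ has upper growth rate at least $\mathcal F-2\delta$. On this set $w_{\tau,n}=1$ for small $\tau$, by Lemma~\ref{Lhyp}. Also $J_n\ge(1-e^{-n\alpha})^de^{n(\Sigma^+(\mu)-d\delta)}$ there, by~\eqref{Jlow}. Now let $\delta\to0$.
\end{proof}

We can now prove the theorems stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{T2}]
Proposition~\ref{Pup}(i) and the variational principle give $P(\varphi,w_{\tau,n}^\theta)\le\Pt(\varphi)$ for every $\tau>0$. Since $\varphi$ is admissible, Proposition~\ref{Plow} gives the reverse inequality in the limit $\tau\to0$.
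\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
Part (a) is Proposition~\ref{Pup}(ii) with $a_n=J_n^\theta$ and $b=0$, together with the last inequality of Proposition~\ref{Plow}.

For (b), let $\beta'<\beta$ and $\theta>1/(r-1)$. For both choices of $E_n$ and all large $n$ we have, by~\eqref{Jlow},
\begin{equation}\label{ind}
1_{E_n}\le e^{-\theta\beta'n}J_n^\theta .
\end{equation}
Consider the weight $a_n=1_{E_n}$ and a subsequence along which $\nu_{n_i}\to\mu$. Apply Proposition~\ref{Pup}(ii), and let $\beta'\to\beta$ and $\theta\to1/(r-1)$ while $\mu$ stays fixed. This gives
\begin{equation}\label{fin}
\limsup_{i\to\infty}\frac1{n_i}\log\sum_{x\in E_{n_i}}e^{S_{n_i}\varphi(x)}\le h_\mu(f)+\int\varphi\,d\mu+\frac{\Sigma^+(\mu)-\beta}{r-1},
\end{equation}
which implies~\eqref{glob}.

By~\eqref{ind}, Lemma~\ref{Ldet} and Theorem~\ref{T4}, for all $m\ge1$ and $\gamma>0$ the left side of~\eqref{loc} is at most
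\[
\gamma+\theta\Big(\frac1m\max_\Lambda\psi_m+\frac{d\log3}{2m}-\beta'\Big).
\]
Letting $\gamma\to0$, $m\to\infty$, $\beta'\to\beta$ and $\theta\to1/(r-1)$, we obtain~\eqref{loc}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Let $E_n$ be either of the two sets in the statement. By~\eqref{Jlow} we have $E_n\supset\SFix(f^n,\alpha)$ for large $n$. So Proposition~\ref{Plow} and admissibility give $P(\varphi,1_{E_n})\ge\Pt(\varphi)$. Since $r=\infty$, inequality~\eqref{fin} applies to $E_n$ with last term equal to zero. Thus every accumulation point $\mu$ along a subsequence realizing $P(\varphi,1_{E_n})$ satisfies
\[
\Pt(\varphi)\le P(\varphi,1_{E_n})\le h_\mu(f)+\int\varphi\,d\mu\le\Pt(\varphi).
\]
This proves all the assertions.
\end{proof}

\noindent{\it Remarks.}\\
(i) Theorem~\ref{T4}, Proposition~\ref{Pup} and the inequalities in Theorem~\ref{T3} do not use the invertibility of $f$. They hold for $C^r$-maps.\\
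(ii) By~\eqref{glob}, for any $r>1$ and any $\beta$ the number of points with $J_n\ge e^{-\beta n}$ grows at most exponentially. Superexponential growth as in~\cite{Kal} can therefore occur only if $\frac1n\log J_n$ is unbounded below on the points counted.\\
(iii) The lower bounds need some hypothesis on $\varphi$. The product of an Anosov diffeomorphism with an irrational rotation has positive entropy and no periodic points; compare~\cite[Example~1]{GW}.
\medskip

The following example shows that the constants in Theorem~\ref{T3} cannot be lowered. It uses the familiar device of small oscillations along an interval of homoclinic tangencies; see for instance~\cite{DN}.

\begin{example}\label{ex}
Fix $1<r<\infty$ and numbers
\[
0<\alpha<a<\log2,\qquad0<b<\frac{\log2-a}{r-1}.
\]
In a chart of the sphere $S^2$ consider the rectangles $R=[-\frac34,\frac34]\times[-\frac32,\frac32]$ and $R'=[\frac78,\frac98]\times[-\frac18,\frac18]$. The maps $(x,y)\mapsto(2x,y/2)$ on $R$ and $(x,y)\mapsto(-y,x)$ on $R'$ preserve orientation and have disjoint domains and disjoint images. So they extend to a $C^\infty$-diffeomorphism $f_0$ of $S^2$.

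Let $I_n=[1+\frac1{n+1},1+\frac1n]$. Let $\phi_n$ be a smooth bump function supported in the interior of $I_n$ and equal to $1$ on its middle third, with derivatives of each order bounded polynomially in $n$. Put
\[
g(x)=\sum_{n\ge n_0}\phi_n(x)\,2^{-n}\big(2x+e^{(a-b)n}\sin(e^{bn}x)\big).
\]
The $C^r$-norm of the $n$-th term is at most a polynomial in $n$ times $2^{-n}e^{(a+(r-1)b)n}$, which decays exponentially. Hence $g$ is $C^r$, and it is $C^r$-small if $n_0$ is large. Let $\phi$ be a bump function supported in $(-\frac18,\frac18)$ and equal to $1$ near $0$. Then $h(x,y)=(x,y-\phi(y)g(x))$ is a $C^r$-diffeomorphism supported in $R'$. Set $f=f_0\circ h$. On $R'$ we have $f(x,y)=(g(x)-y,x)$ for small $|y|$.

Let $x$ be a zero of $\sin(e^{bn}x)$ in the middle third of $I_n$, where $n\ge n_0$. There are $e^{bn+o(n)}$ such zeros. The point $z=(x,2^{-n}x)$ is mapped to $(2^{-n}x,x)$ and returns to $z$ after $n$ further steps in $R$. Moreover,
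\[
Df^{n+1}(z)=\begin{pmatrix}2^n&0\\0&2^{-n}\end{pmatrix}\begin{pmatrix}g'(x)&-1\\1&0\end{pmatrix}
\]
has determinant $1$ and trace $2\pm e^{an}$. For large $n_0$, therefore, $z$ is a saddle with positive exponent in $(\alpha,\log2)$, and $J_{n+1}(z)=e^{an}$. For fixed $n$ these points $z$ form a set of $\dist_{n+1}$-diameter $O(n^{-2})$.

Let $\Lambda$ be the closure of the union of all these orbits. It contains in addition only the fixed point $0$ and the homoclinic orbit of $(1,0)$. Hence every ergodic measure on $\Lambda$ is periodic, $h_{\rm top}(f|\Lambda)=0$, and $\Sigma^+(\Lambda)=\log2$. Take $\varphi=0$ and $E_n=\SFix(f^n,\alpha)$. The right sides of~\eqref{glob} and~\eqref{loc} both equal $(\log2-\alpha)/(r-1)$. The left sides are at least $b$, which can be chosen arbitrarily close to this number. In particular, for each finite $r$ the saddles with exponents away from zero can grow faster than the entropy of $f|\Lambda$.

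Finally, if $0<\theta<1/(r-1)$, choose $\alpha$ and $a$ so small that $b>\theta\log2$ is allowed. Then the inequality in Theorem~\ref{T3}(a) fails.
\end{example}

Our results concern exponential rates only. In view of~\cite{LT2} the following question is natural.

\medskip
\noindent{\bf Open problem.} Let $f$ be a $C^\infty$-diffeomorphism of a closed manifold of dimension at least three. Suppose that $f$ has a unique measure of maximal entropy, and that this measure is mixing and hyperbolic. Under what further conditions is $\#\SFix(f^n,\alpha)$ asymptotic to $e^{nh_{\rm top}(f)}$ for small $\alpha$?

\end{document}
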